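\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\uu}{\mathbf u}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\ww}{\mathbf w}
\newcommand{\zz}{\mathbf z}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Global minimality of radial cavitation]{Global minimality of radial cavitation in incompressible and nearly incompressible elastic solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three-dimensional elastic bodies with stored energy $|F|^p/p$, $p\in[2,3)$, subject to a uniform dilatation at the boundary. For incompressible materials, Ball's radial cavitating deformation is shown to minimise the energy among all Sobolev deformations, whatever the number, position and shape of their cavities. The same result, together with the exact critical stretch, is obtained for compressible materials whose bulk modulus exceeds an explicit constant.
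\end{abstract}

\maketitle

\section{Introduction}

Rubber subject to a large triaxial tension develops holes in its interior. Gent and Lindley \cite{GL} explained this phenomenon as an elastic instability and found, for a neo-Hookean material, a critical tension equal to $5/2$ times the shear modulus. The variational theory starts with Ball \cite{Ba82}. He minimised the elastic energy among the \emph{radial} deformations of a ball whose boundary is stretched by a factor $\lambda$, and showed that the minimiser opens a cavity at the centre when $\lambda$ exceeds a critical value. We refer to \cite{Ba02,MS,Si} for later developments and further references.

Much less is known when the symmetry is not imposed. A competitor may open infinitely many cavities of any shape, and rotate the material around each of them differently. Whether the radial solution is still a minimiser has been a question since \cite{Ba82}. The answer depends on the material: for certain energies of slow growth, James and Spector \cite{JS} lower the energy by means of filamentary voids.

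The closest positive results we know are due to Sivaloganathan and Spector \cite{SS}. They prove global minimality for spherical shells by applying the isoperimetric inequality to the images of concentric spheres, so their argument concerns a single hole in a prescribed position. For unrestricted cavities, lower bounds for the critical stretch are given in \cite{MSS,BZ}, without identifying it with the radial one. Energy estimates for finitely many small holes, when the growth exponent equals the dimension, can be found in \cite{HS}. As far as we know, the question has remained open even for the incompressible neo-Hookean solid.

In this paper we answer it for the energies
\begin{equation}\label{energy}
\int_\Omega W(D\uu)\,dx,\qquad W(F)=\frac1p|F|^p+h(\det F),\qquad 2\le p<3,
\end{equation}
where $\Omega\subset\R^3$ is bounded and open and $\uu(x)=\lambda x$ on $\partial\Omega$. We work under two alternative sets of assumptions: Hypotheses \ref{inc} describe incompressible materials, and Hypotheses \ref{com} nearly incompressible ones. In both cases the radial deformation is a global minimiser for every $\lambda$ (Theorem \ref{main}). For instance, if $\det D\uu=1$ and $\lambda\ge1$, we obtain the sharp estimate
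\begin{equation}\label{neo}
\int_\Omega|D\uu|^2dx\ge\Big(6\lambda^2-\frac3\lambda\Big)|\Omega|.
\end{equation}
We do not treat exponents $p<2$, nor compressible materials with a small bulk modulus.

One step of our proof resembles the idea on which Angiuli, Lorenzi and Pallara \cite{ALP} base their analysis of parabolic systems with uncoupled diffusion: a convex function of the vector-valued solution, or of its gradient, is dominated pointwise by a scalar evolution. We need such a bound only for the heat system, where it follows from Jensen's inequality, with the Euclidean norm replaced by a convex function $\varphi$ adapted to the determinant. The heat flow then preserves the constraint $\varphi(D\uu)\le t$, and this gives a sharp inequality for the projection onto the constraint. From it we deduce that
\begin{equation}\label{qc-intro}
\int_\Omega L_t(D\uu)\,dx\ge L_t(\lambda I)|\Omega|,\qquad t>0,
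\end{equation}
for explicit functions $L_t$ which equal the determinant near the origin and grow linearly at infinity. Because of this growth, \eqref{qc-intro} holds also for maps with cavities.

Superpositions of the functions $L_t(F)$ are not enough to obtain \eqref{neo}, since the required weight is negative for small strains. We overcome this difficulty by using $L_t(F-aI)$, with $a$ close to $2/3$. The resulting lower bound is not frame indifferent, and the inequalities which control the rotations are proved in the Appendix.

Some ingredients come from elsewhere. The use of invariant convex sets in variational inequalities goes back to Brezis and Stampacchia \cite{BS}. The idea of truncating through an obstacle problem to obtain sharp constants is due to Ouyang, Spector and Stockdale \cite{OSS}. It has recently led to the proof of Iwaniec's conjecture and of the quasiconvexity of the planar functions of Burkholder and \v Sver\'ak, see \cite{AAB,BSD}; the function $L_t$ is a three-dimensional analogue of \v Sver\'ak's. Field theory was applied to radial cavitation in \cite{Si}.

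Sections \ref{s-trunc} and \ref{s-L} are devoted to \eqref{qc-intro}, and Section \ref{s-main} to the main theorem. The last section collects some examples.

\subsection*{Notations}
Maps with values in $\R^3$ are written in bold. For $3\times3$ matrices, $A:B=\Tr(A^TB)$, $|A|^2=A:A$, $\cof A$ is the cofactor matrix and $e_2(A)=\Tr\cof A$. Every $B$ can be written as $R_1\diag(b_1,b_2,b_3)R_2$ with $R_1,R_2\in SO(3)$ and $b_1\ge b_2\ge|b_3|$. The $b_i$ are the \emph{signed singular values} of $B$. Primes denote derivatives of functions of one variable, and $C$ denotes a constant which may change from line to line.

\section{Preliminary results}

Throughout, $p\in[2,3)$ and $W$ is given by \eqref{energy}. We assume one of the following two sets of hypotheses, which also define the admissible class $\mathcal A_\lambda$.

\begin{hyp}\label{inc}
$h=0$, $\lambda\ge1$, and $\mathcal A_\lambda$ consists of the maps $\uu\in\lambda x+W^{1,p}_0(\Omega;\R^3)$ such that $\det D\uu=1$ a.e.
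\end{hyp}

\begin{hyp}\label{com}
\begin{enumerate}[\rm(i)]
\item $h\in C^3((0,+\infty))$ is convex, $h'(J_*)=0$ for some $J_*\ge1$, and $h''\ge K:=300/(3-p)$ in $[J_*,1.03J_*]$;
\item $\lambda>0$, and $\mathcal A_\lambda$ consists of the maps $\uu\in\lambda x+W^{1,p}_0(\Omega;\R^3)$ such that $\det D\uu>0$ a.e. and $\int_\Omega\det D\uu\,dx\le\lambda^3|\Omega|$.
\end{enumerate}
\end{hyp}

\begin{rmk}
The determinant is the pointwise one. By the area formula, the last condition holds if $\uu$ is one-to-one a.e. with values in $\lambda\Omega$. No further invertibility condition, such as (INV) in \cite{MS}, is imposed, so our lower bounds apply to those smaller classes too.
\end{rmk}

We begin with the radial solutions of \cite{Ba82}, for which we need quantitative bounds. The gradient of $\uu(x)=s(|x|)x$ is conjugate by a rotation to $F_s=\diag(s,s,r)$, where $r=s+|x|s'$. We take $s$ as the independent variable and $J=\det F_s$ as the unknown. Given $J=J(s)$, we set
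\begin{equation}\label{defs}
r=\frac J{s^2},\quad N=2s+r,\quad \mu=|F_s|^{p-2},\quad
P(s)=\int_s^{\infty}\frac{\mu N'+\mu'r}{t^2}\,dt,
\end{equation}
and
\begin{equation}\label{defE}
E(s)=W(F_s)+(s-r)(\mu r+Ps^2).
\end{equation}
A \emph{profile starting at $\ell$} is a nonincreasing function $J\in C^1([\ell,+\infty))$ such that
\begin{equation}\label{pinch}
1-\frac{1-v}{50}\le\frac{J(s)}{\ell^3}\le1,\qquad
0.99\le\frac{N'(s)}{2(1-v^3)}\le1.007,\qquad v=\frac\ell s<1,
\end{equation}
and which, under Hypotheses \ref{com}, solves the equilibrium equation $h'(J)=P$. Under Hypotheses \ref{inc} we only use the profile $J=1$, which starts at $\lambda_c:=1$.

\begin{prop}\label{profile}
Under Hypotheses $\ref{com}$ there exist $\lambda_c>J_*^{1/3}$ and a profile starting at $\lambda_c$. Moreover, for every $\ell\in(J_*^{1/3},\lambda_c)$ there exists $\Lambda>1$ such that, when $h$ is replaced by $\Lambda h$, there is a profile starting at $\ell$.
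\end{prop}

\begin{proof}
Set $\kappa=J/s^3$, $\vartheta=(p-2)/(2+\kappa^2)$ and $k=\max\{h'',K\}$. For $\ell,\Lambda\ge1$ consider the equation
\begin{equation}\label{ode}
J'=-2\varepsilon s^2(1-\kappa),\qquad
\varepsilon=\frac{1+\vartheta\kappa(1+\kappa)}{1+\vartheta\kappa^2+\Lambda k(J)s^4/\mu},
\end{equation}
with $J(\ell)=\ell^3$. Since $\kappa'<0$ whenever $\kappa=1$, we have $\kappa<1$ and $J'<0$ for $s>\ell$, as long as $J>0$. The numerator of $\varepsilon$ is at most $5/3$ and $\mu\le\sqrt3s^{p-2}$. Hence
\[
0<\varepsilon\le\frac{3-p}{100\Lambda}s^{p-6},\qquad
0\le\ell^3-J(s)\le\frac{\ell^{p-3}-s^{p-3}}{50\Lambda}\le\frac{\ell^3(1-v)}{50\Lambda}.
\]
Thus the solution is global. As $N'=2(1-\kappa)(1-\varepsilon)$ and $1\le(1-\kappa)/(1-v^3)\le1+1/150$, it satisfies \eqref{pinch}.

The limit $j(\ell,\Lambda)$ of $J$ at infinity is attained locally uniformly in $(\ell,\Lambda)$, so $j$ is continuous. Using $\mu'r=\mu\vartheta\kappa\,(2(1-\kappa)+\kappa N')$, we can rewrite \eqref{ode} as $\Lambda k(J)J'=P'$. If $\ell^3\le1.03J_*$ and $j(\ell,\Lambda)=J_*$, then $k(J)=h''(J)$ and therefore $\Lambda h'(J)=P$.

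Now $j(\ell,1)<J_*$ when $\ell^3=J_*$, and $j(\ell,1)\ge0.98\ell^3>J_*$ when $\ell^3=1.03J_*$. Let $\lambda_c$ be the smallest $\ell>J_*^{1/3}$ such that $j(\ell,1)=J_*$. For $\ell\in(J_*^{1/3},\lambda_c)$ we have $j(\ell,1)<J_*$, while $j(\ell,\Lambda)\to\ell^3>J_*$ as $\Lambda\to+\infty$. The last assertion follows.
\end{proof}

\begin{prop}\label{radial}
Let $\lambda>\lambda_c$ and let $s=s(R)$ solve $Rs'=r(s)-s$ in $(0,1]$, with $s(1)=\lambda$. If $\Omega$ is the unit ball, then $\uu_\lambda(x)=s(|x|)x$ belongs to $\mathcal A_\lambda$, opens a cavity at the origin, and has energy $E(\lambda)|\Omega|<W(\lambda I)|\Omega|$.
\end{prop}

\begin{proof}
Clearly $s\to+\infty$ as $R\to0$. The derivative of $\log(Rs)$ with respect to $s$ is $-r/(s(s-r))$, which is integrable at infinity. So $Rs$ has a positive limit, and $\uu_\lambda\in\mathcal A_\lambda$ because $p<3$ and $J\le\lambda^3$.

Let $T=\mu r+Ps^2$. From \eqref{defs} we get $T'=2sP-2\mu$, while $\frac d{ds}W(F_s)=\mu(2s+rr')+PJ'$. It follows that $E'=3T$, whence
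\[
\frac d{dR}\big(R^3E(s)\big)=3R^2W(F_s).
\]
Since $E(s)=O(s^p)$, integration over $(0,1)$ gives the energy. Under Hypotheses \ref{com}, $E(\lambda)$ is the value at $\lambda$ of the tangent at $r(\lambda)$ to the strictly convex function $\rho\mapsto W(\diag(\lambda,\lambda,\rho))$, which yields the strict inequality. Under Hypotheses \ref{inc}, that inequality is read with the usual convention $W(F)=+\infty$ for $\det F\ne1$.
\end{proof}

\section{Truncation of gradient fields}\label{s-trunc}

In this section $\T$ is a flat three-dimensional torus and $\varphi$ is a convex, positively $1$-homogeneous function on matrices such that $0<\varphi(A)\le|A|$ for $A\ne0$. We fix $t>0$ and a matrix $B_0$ with $\varphi(B_0)<t$, and we set
\[
\mathcal K=\{\g\in W^{1,\infty}(\T;\R^3):\ \varphi(B_0+D\g)\le t\ \text{ a.e.}\}.
\]
This is a nonempty closed convex subset of $L^2(\T;\R^3)$.

Let $\mathbf G(\delta)$ and $G(\delta)$ be the vector-valued and the scalar heat semigroups on $\T$. Jensen's inequality gives
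\begin{equation}\label{domination}
\varphi(B_0+D\mathbf G(\delta)\g)\le G(\delta)\varphi(B_0+D\g),\qquad\delta>0.
\end{equation}
This is an elementary analogue of the pointwise estimates of \cite{ALP}. It shows that $\mathbf G(\delta)$ maps $\mathcal K$ into itself.

\begin{prop}\label{trunc}
Let $\f\in C^\infty(\T;\R^3)$ and let $\g$ be its $L^2$-projection onto $\mathcal K$. Set $B=B_0+D\f$ and $\tilde B=B_0+D\g$. Then
\begin{enumerate}[\rm(i)]
\item $\int_\T(B-\tilde B):\tilde B\,dx\ge0$;
\item at almost every point, either $\varphi(\tilde B)=t$ or $\tilde B=B$.
\end{enumerate}
\end{prop}

\begin{proof}
The projection satisfies
\begin{equation}\label{VI}
\int_\T(\f-\g)\cdot(\g_1-\g)\,dx\le0,\qquad\g_1\in\mathcal K.
\end{equation}

(i) Take $\g_1=\mathbf G(\delta)\g$, divide by $\delta$ and let $\delta\to0^+$. We get $\int_\T(D\f-D\g):D\g\,dx\ge0$. This is the claim, since $D\f-D\g$ has zero mean.

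(ii) It suffices to prove that $\f=\g$ at every point where $\g$ is differentiable and $\gamma:=t-\varphi(\tilde B)>0$, because $D\f=D\g$ a.e. in $\{\f=\g\}$. We place the origin at such a point and set $\zz(x)=\g(0)+D\g(0)x-\g(x)$. Fix a small ball $U$ centred at $0$ in which $|\zz(x)|\le\gamma|x|/5$. For $\rho>0$ and a unit vector $\xi$, let
\[
\eta=(1+|x|/\rho)^{-5},\qquad\ww=\eta\,(\zz+\gamma\rho\xi/5).
\]
Then
\[
\tilde B+D\ww=(1-\eta)\tilde B+\eta\tilde B(0)+(\zz+\gamma\rho\xi/5)\otimes\nabla\eta.
\]
As $|\nabla\eta|=5\eta/(\rho+|x|)$, the last term has norm at most $\gamma\eta$ in $U$. Hence $\varphi(\tilde B+D\ww)\le t$ a.e. in $U$.

Fix $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Since $|\ww|\le C\rho^5$ on the support of $\nabla\zeta$, convexity gives $\varphi(\tilde B+D(\zeta\ww))\le t+C\rho^5$. Recalling that $\varphi(B_0)<t$, we find $C_1$ such that $(1-C_1\rho^5)(\g+\zeta\ww)\in\mathcal K$ for small $\rho$. By \eqref{VI},
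\[
\int_U(\f-\g)\cdot\zeta\ww\,dx\le C\rho^5.
\]
Divide by $\rho^4$, substitute $x=\rho y$ and let $\rho\to0^+$. Since $\zz(x)=o(|x|)$ and $(1+|y|)^{-4}$ is integrable in $\R^3$, dominated convergence yields $(\f(0)-\g(0))\cdot\xi\le0$. As $\xi$ is arbitrary, $\f(0)=\g(0)$.
\end{proof}

\section{Lower bounds with linear growth}\label{s-L}

We now choose $\varphi(A)$ as the largest root of the polynomial
\[
t\mapsto4t^3-|A|^2t-\det A.
\]
All the roots are real, since $27(\det A)^2\le|A|^6$. The polynomial is homogeneous in $(t,A)$, so G\aa rding's theorem on hyperbolic polynomials \cite{Ga} shows that $\varphi$ is convex and positively $1$-homogeneous. If $a_i$ are the signed singular values of $A$, the polynomial equals $-a_1(a_2+a_3)^2/2$ at $t=a_1/2$, and it is positive for $t>|A|$. Thus $a_1/2\le\varphi(A)\le|A|$.

For a matrix $B$ with signed singular values $b_i$, we define
\[
\nu(B)=\max\{b_1\,v_2\cdot v_3+b_2\,v_3\cdot v_1+b_3\,v_1\cdot v_2:\ v_i\in\R^2,\ |v_i|=1\}.
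\]
We say that $B$ is \emph{of the first kind} if $b_1b_2+b_2b_3+b_3b_1\ge0$, and \emph{of the second kind} otherwise. Matrices with nonnegative determinant are of the first kind. We shall use the signed von Neumann inequality $A:B\le\sum_ia_ib_i$, see \cite{DM}. In particular, $\Tr B\le\sum_i b_i\le\nu(B)$.

\begin{lem}\label{nu}
\begin{enumerate}[\rm(i)]
\item If $B$ is of the first kind, then $\nu(B)=b_1+b_2+b_3$.
\item If $B$ is of the second kind, then $d:=-\det B>0$, $|\cof B|^2=2d\,\nu(B)$ and $\nu(B)\le|B|$.
\item If $\varphi(A)=1$, then $(A+\cof A):B\le2\nu(B)$ for every $B$.
\end{enumerate}
\end{lem}

\begin{proof}
If $b_3\ge0$, (i) is obvious. If $b_3<0$, let $d=-\det B$ and $c_i=\sqrt d/b_i$, so that $b_i=-c_jc_k$ for distinct $i,j,k$. Then
\[
2\nu(B)=\sum_ic_i^2-\min\Big|\sum_ic_iv_i\Big|^2,\qquad0<c_1\le c_2\le-c_3.
\]
The matrix is of the first kind exactly when $c_1+c_2\le|c_3|$. In this case the minimum is attained when $v_1=v_2=v_3$, which proves (i). Otherwise the $|c_i|$ are the sides of a triangle, the minimum is zero, and $2\nu(B)=\sum c_i^2=|\cof B|^2/d$. Moreover,
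\[
4\big(|B|^2-\nu(B)^2\big)=2\sum_{j<k}c_j^2c_k^2-\sum_ic_i^4\ge0
\]
by Heron's formula. This proves (ii).

If $\varphi(A)=1$, then $|a_i|\le2$ and $a_1^2+a_2^2+a_3^2+a_1a_2a_3=4$. Write $a_2=2\cos\alpha_2$ and $a_3=2\cos\alpha_3$. Solving for $a_1$ gives $a_1=-2\cos(\alpha_2\pm\alpha_3)$. Thus we may assume that $a_i=2\cos\alpha_i$ for all $i$, with $\alpha_1+\alpha_2+\alpha_3=\pi$. It follows that
\[
a_i+a_ja_k=2\cos(\alpha_j-\alpha_k).
\]
The set of triples $(v_2\cdot v_3,v_3\cdot v_1,v_1\cdot v_2)$ is invariant under permutations and under changes of two signs. Hence it contains the signed singular values of $(A+\cof A)/2$, and (iii) follows from von Neumann's inequality.
\end{proof}

Consider the polynomial $Q_B(t)=2t^3-\nu(B)t^2+\det B$, which decreases in $[0,\nu(B)/3]$ and increases afterwards. For $B\ne0$, Lemma \ref{nu}(iii) with $A=B/\varphi(B)$ gives $Q_B(\varphi(B))\le0$. So $Q_B$ has a unique root $\tau(B)\ge\nu(B)/3$, and $Q_B\le0$ in $[\varphi(B),\tau(B)]$. The function $\tau$ is continuous, positively $1$-homogeneous and comparable with $|B|$. If $B$ is of the first kind, then $Q_B(b_i)=b_i(b_i-b_j)(b_i-b_k)$, whence
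\begin{equation}\label{between}
b_2\le\tau(B)\le b_1.
\end{equation}
For $t>0$ we set
\[
L_t(B)=\begin{cases}\det B,&\tau(B)\le t,\\ t^2\nu(B)-2t^3,&\tau(B)>t.\end{cases}
\]
This function is continuous and satisfies
\begin{equation}\label{growth}
|L_t(B)|\le C\min\{t^2|B|,|B|^3\}.
\end{equation}
From the sign of $Q_B$ we also get
\begin{equation}\label{majorant}
L_t(B)\ge t^2\nu(B)-2t^3\ \text{ for every }B,\qquad L_t(B)\ge\det B\ \text{ if }\varphi(B)\le t.
\end{equation}

\begin{thm}\label{qc}
For all $b,t>0$ and $\f\in W^{1,1}_0(\Omega;\R^3)$,
\[
\int_\Omega L_t(bI+D\f)\,dx\ge L_t(bI)|\Omega|.
\]
\end{thm}

\begin{proof}
Note that $\varphi(bI)=\tau(bI)=b$. If $t\le b$, it is enough to integrate the inequality $L_t(B)\ge t^2\Tr B-2t^3$, which is an equality at $B=bI$.

Let $t>b$. By \eqref{growth} and density, we may assume that $\f\in C^\infty_c(\Omega;\R^3)$. We extend $\f$ by zero to a cube containing $\overline\Omega$ and regard the cube as a torus $\T$. We have to show that the mean of $L_t(bI+D\f)$ over $\T$ is at least $b^3$.

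Apply Proposition \ref{trunc} with $B_0=bI$, and set
\[
Y=\tfrac12\big[t\,(B-\tilde B):\tilde B+B:\cof\tilde B-\det\tilde B\big].
\]
The last two terms are null Lagrangians, and the means of $B:\cof\tilde B$ and $\det\tilde B$ are $3b^3$ and $b^3$. By Proposition \ref{trunc}(i), the mean of $Y$ is at least $b^3$.

It remains to check that $Y\le L_t(B)$ a.e. Where $\tilde B=B$, we have $\varphi(B)\le t$ and $Y=\det B$. Where $\varphi(\tilde B)=t$, we have $t|\tilde B|^2+\det\tilde B=4t^3$, and Lemma \ref{nu}(iii) gives
\[
Y=\tfrac12B:(t\tilde B+\cof\tilde B)-2t^3\le t^2\nu(B)-2t^3.
\]
In both cases we conclude by \eqref{majorant}.
\end{proof}

\section{Minimality of the radial deformations}\label{s-main}

\begin{thm}\label{main}
Assume Hypotheses $\ref{inc}$ or Hypotheses $\ref{com}$. Then
\[
\min_{\uu\in\mathcal A_\lambda}\frac1{|\Omega|}\int_\Omega W(D\uu)\,dx=
\begin{cases}W(\lambda I),&\lambda\le\lambda_c,\\ E(\lambda),&\lambda>\lambda_c.\end{cases}
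\]
In particular, the map $\lambda x$ is a minimiser if and only if $\lambda\le\lambda_c$. If $\lambda>\lambda_c$ and $\Omega$ is the unit ball, then the cavitating map $\uu_\lambda$ is a minimiser.
\end{thm}

\begin{proof}
For $\lambda>\lambda_c$ the value $E(\lambda)$ is attained: fill $\Omega$, up to a null set, with disjoint balls and use a scaled copy of $\uu_\lambda$ in each of them.

The core of the proof is the following assertion: \emph{if $J$ is a profile starting at $\ell$ and $\lambda\ge\ell$, then}
\begin{equation}\label{aim}
\int_\Omega W(D\uu)\,dx\ge E(\lambda)|\Omega|,\qquad\uu\in\mathcal A_\lambda.
\end{equation}
Since $E(\ell)=W(\ell I)$, this settles the case $\lambda\ge\lambda_c$. The remaining cases occur only under Hypotheses \ref{com}. If $J_*^{1/3}<\lambda<\lambda_c$, let $\Lambda$ be given by Proposition \ref{profile} with $\ell=\lambda$, and write
\[
W(F)=\frac1\Lambda\Big(\frac1p|F|^p+\Lambda h(\det F)\Big)+\Big(1-\frac1\Lambda\Big)\frac1p|F|^p.
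\]
The map $\lambda x$ minimises the integral of the first term by \eqref{aim}, and that of the second by convexity. If $\lambda^3\le J_*$, then $h'(\lambda^3)\le0$, and the claim follows from Jensen's inequality and Hypotheses \ref{com}(ii).

So, let us prove \eqref{aim}. Replacing $\uu$, $h$ and $J$ by $\uu/\ell$, $\ell^{-p}h(\ell^3\cdot)$ and $\ell^{-3}J(\ell\,\cdot)$, we may assume that $\ell=1$. We call a matrix $F$ admissible if $\det F=1$ under Hypotheses \ref{inc}, and if $\det F>0$ under Hypotheses \ref{com}.

\medskip
\emph{Step 1: splitting the energy.} Let $S=|F_s|^2$. Since $0\le N'\le2(s-r)/s$, the derivative $S'=4(s-r)+2rN'$ satisfies
\begin{equation}\label{Sprime}
4(s-r)\le S'\le8(s-r).
\end{equation}
Hence $\mu=\mu_0+\beta$, where $\mu_0=\mu(1)$ and $\beta$ is nonnegative and nondecreasing. Accordingly, $P=\mu_0P_0+P_1$, where
\[
P_0(s)=\int_s^\infty\frac{N'}{t^2}\,dt,\qquad P_1(s)=\int_s^\infty\frac{\beta N'+\beta'r}{t^2}\,dt
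\]
are nonincreasing. Set
\[
k_0(s)=\int_1^sP_0J'dt,\qquad k_1=h(J)-\mu_0k_0,\qquad H_i(s,d)=k_i(s)+P_i(s)(d-J(s)).
\]
Then $\partial_sH_i=P_i'(d-J)$. We claim that, for admissible $F$,
\begin{equation}\label{split}
\mu_0H_0(s_0,\det F)+H_1(s_1,\det F)\le h(\det F),\qquad s_0,s_1\ge1.
\end{equation}
Under Hypotheses \ref{inc} all the terms vanish. Otherwise, choose $s$ between $s_0$ and $s_1$ so that $J(s)$ is as close as possible to $\det F$. This point maximises both $H_0(\cdot,\det F)$ and $H_1(\cdot,\det F)$ in that interval. So the left-hand side of \eqref{split} is at most $h(J(s))+h'(J(s))(\det F-J(s))$, and the convexity of $h$ gives the claim.

\medskip
\emph{Step 2: the quadratic part.} Let $a=1/P_0(1)$ and define the following functions of $s\ge1$:
\begin{equation}\label{param}
\sigma=s-a,\qquad q=aP_0,\qquad\theta=1-q,\qquad M=\frac{sP_0-1}\sigma=P_0-\frac\theta\sigma.
\end{equation}
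We have $-\sigma^2M'=\sigma N'/s-\theta$. By Lemma \ref{numbers}, $a<1$ and $0\le-M'\le Cs^{-2}$. Moreover, $M(1)=1/a$ and $M(+\infty)=0$. Consider the polynomials
\[
\Phi_s(F)=H_0(s,\det F)-e_2(F)+N\Tr F-\frac{N^2}2-\frac\theta\sigma\det(F-sI).
\]
Write $Z=F-sI$ and $B=F-aI$. We use $N'=-s^2P_0'$, $\sigma M'=sP_0'+P_0-M$ and the identity $\det F-J-s^2(\Tr F-N)=\det Z+s\,e_2(Z)$ to compute
\begin{align}
\partial_s\Phi_s(F)&=P_0'\big(\det Z+s\,e_2(Z)\big)-(P_0'-M')\det Z+(P_0-M)e_2(Z)\notag\\
&=M'\big(\det Z+\sigma e_2(Z)\big)=M'\big(\det B-\sigma^2\Tr B+2\sigma^3\big).\label{dPhi}
\end{align}
Now set
\[
\Phi(F)=\Phi_1(F)-\int_1^\infty M'(t)\big(L_{t-a}(B)-\det B\big)dt.
\]
The choice of $a$ makes $\Phi_1(F)-a^{-1}\det B$ an affine function of $F$. Thus $\Phi$ is the sum of an affine function and of a positive superposition of the functions $L_{t-a}(F-aI)$. Fubini's theorem applies by \eqref{growth}, and Theorem \ref{qc} with $b=\lambda-a$ gives
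\begin{equation}\label{Phi-int}
\int_\Omega\Phi(D\uu)\,dx\ge\Phi(\lambda I)|\Omega|.
\end{equation}

Given $F$, let $s=\max\{1,a+\tau(B)\}$. Since $-\sigma^2M'=(N-s\theta)'$, formula \eqref{dPhi} shows that
\[
\Phi(F)=\Phi_s(F)+(N-3-s\theta)(\nu(B)-\Tr B).
\]
In particular, with all the functions evaluated at $\lambda$,
\begin{equation}\label{Phi-val}
\Phi(\lambda I)=\Phi_\lambda(\lambda I)=\tfrac12|F_\lambda|^2+k_0+(\lambda-r)(r+P_0\lambda^2).
\end{equation}
Next we prove that, for the same $s$,
\begin{equation}\label{Phi-pt}
\Phi(F)\le\tfrac12|F|^2+H_0(s,\det F).
\end{equation}
As $|F|^2+2e_2(F)=(\Tr F)^2+\frac12|F-F^T|^2$, this amounts to
\begin{multline}\label{need}
\tfrac12(\Tr B-n\sigma)^2+\tfrac14|B-B^T|^2+\frac\theta\sigma\det(B-\sigma I)\\
\ge(N-3-s\theta)(\nu(B)-\Tr B),
\end{multline}
where $n=(N-3a)/\sigma=2-(a-r)/\sigma$. If $s=1$, then $\theta=0$, $N=3$ and \eqref{need} is obvious. If $s>1$, then $\tau(B/\sigma)=1$, and Lemma \ref{numbers}(iii) gives
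\[
N-3-s\theta=\theta\sigma(n-1)+q(N-3)-(3-2a)\theta\le\theta\sigma\big(n-1+\tfrac56q\big).
\]
By Lemma \ref{numbers}(ii) we can apply Lemma \ref{algebra} to $B/\sigma$, and \eqref{need} follows.

\medskip
\emph{Step 3: the remaining part.} Let $V(F)=\frac1p|F|^p-\frac{\mu_0}2|F|^2$ and
\[
\omega=s^{-2}\big(\beta(s+r)\big)'=-(P_1-\beta/s)'.
\]
Then $\omega=O(s^{p-4})$ and $\int_1^\infty\omega\,dt=P_1(1)$. We claim that $\omega\ge0$. This is clear if $p=2$. It is also clear for $s\ge1.3$, where $(s+r)'=N'-1\ge0$ by \eqref{pinch}. If $p>2$ and $1<s\le1.3$, then $S\le5$, and $S-3\le0.6S'$ by \eqref{Sprime}, since $s-r$ is increasing. Hence
\[
\frac{\beta'}\beta\ge\frac{S'}{S\log(S/3)}\ge\frac{3S'}{S(S-3)}\ge1\ge-\frac{(s+r)'}{s+r},
\]
and the claim follows. Set
\begin{align*}
\Psi_s(F)&=V(F_s)+H_1(s,\det F)-\frac\beta s(\det F-J)+\beta(s+r)(\nu(F)-N),\\
\Psi(F)&=\Psi_1(F)+\int_1^\infty\omega(t)\big(L_t(F)-\det F\big)dt.
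\end{align*}
Since $\Psi_1(F)-P_1(1)\det F$ is constant, \eqref{growth} and Theorem \ref{qc} give
\begin{equation}\label{Psi-int}
\int_\Omega\Psi(D\uu)\,dx\ge\Psi(\lambda I)|\Omega|.
\end{equation}
The identity $S'/2+J'/s=(s+r)N'$ yields $\partial_s\Psi_s(F)=\omega\,(s^2\nu(F)-2s^3-\det F)$. Thus $\Psi(F)=\Psi_s(F)$ for $s=\max\{1,\tau(F)\}$. In particular,
\begin{equation}\label{Psi-val}
\Psi(\lambda I)=V(F_\lambda)+k_1+(\lambda-r)(\beta r+P_1\lambda^2).
\end{equation}
Let $F$ be admissible, with singular values $f_i$, so that $\nu(F)=\sum f_i$. Since $V$ is a convex function of $|F|^2$, we have $V(F)\ge V(F_s)+\frac\beta2(|F|^2-S)$. Expanding, we obtain
\begin{equation}\label{Psi-pt}
V(F)+H_1(s,\det F)-\Psi(F)\ge\frac\beta2(\nu(F)-N)^2+\frac\beta s\prod_{i=1}^3(f_i-s)\ge0.
\end{equation}
In the last step we used \eqref{between} if $s>1$, and $\beta(1)=0$ otherwise.

\medskip
\emph{Step 4: conclusion.} By \eqref{split}, \eqref{Phi-pt} and \eqref{Psi-pt}, $W\ge\mu_0\Phi+\Psi$ on admissible matrices. By \eqref{Phi-val} and \eqref{Psi-val}, $\mu_0\Phi(\lambda I)+\Psi(\lambda I)=E(\lambda)$. Estimate \eqref{aim} now follows from \eqref{Phi-int} and \eqref{Psi-int}.
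\end{proof}

\section{Examples}

\begin{example}
For the incompressible neo-Hookean material with unit shear modulus, $p=2$ and
\[
\uu_\lambda(x)=(|x|^3+\lambda^3-1)^{1/3}\frac x{|x|},\qquad P(s)=\frac2s-\frac1{2s^4},\qquad E(\lambda)=3\lambda^2-\frac3{2\lambda}.
\]
Theorem \ref{main} gives \eqref{neo}. The least energy needed per unit volume of cavities is $(E(\lambda)-E(1))/(\lambda^3-1)$, which tends to $5/2$ as $\lambda\to1^+$. In this sense, no arrangement of cavities lowers the critical tension of Gent and Lindley.
\end{example}

\begin{example}
Let $h(J)=\frac k2(J-1)^2-3^{p/2-1}\log J$ with $k\ge300/(3-p)$. The reference configuration is stress free and Hypotheses \ref{com}(i) hold. For $\lambda^3\ge J_*$, the proof of Theorem \ref{main} does not use the bound on $\int_\Omega\det D\uu\,dx$. Hence, for these $\lambda$, the energy $W$ (set equal to $+\infty$ if $\det F\le0$) is $W^{1,p}$-quasiconvex at $\lambda I$, in the sense of \cite{BM}, if and only if $\lambda\le\lambda_c$.
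\end{example}

\begin{example}
Let $\det F=1$ and $t\ge1$. Then $\nu(F)$ is the sum of the principal stretches, and $L_t(F)=1+t^2(\nu(F)-2t-t^{-2})_+$. For the incompressible map $\uu_\lambda$ we have $\nu(D\uu_\lambda)={\rm div}\,\uu_\lambda$, and the divergence theorem shows that equality holds in Theorem \ref{qc} for every $t\ge1$. By superposition, $\uu_\lambda$ minimises $\int_\Omega\psi(\nu(D\uu))\,dx$ on the unit ball for \emph{every} convex nondecreasing $\psi$, among all $\uu\in\lambda x+W^{1,1}_0(\Omega;\R^3)$ with $\det D\uu=1$.
\end{example}

\appendix
\section{Algebraic estimates}

Here we prove the two lemmas used in Step 2 of the proof of Theorem \ref{main}.

\begin{lem}\label{numbers}
For a profile starting at $1$, we have $2/3\le a\le0.668$, and the functions in \eqref{param} satisfy, for $s>1$,
\begin{enumerate}[\rm(i)]
\item $\theta\le\sigma N'/s$;
\item $(a-r)/\sigma\le\min\{\frac56q,\frac16+\frac5{18}q\}$;
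\item $N-3\le(3-2a)\theta/q+\frac56\theta\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
An integration by parts gives $1/a=1+2\int_1^\infty Jt^{-5}dt$, which lies in $[1.498,1.5]$ by \eqref{pinch}. Let $v=1/s$ and $w=3+2v+v^2$. Again by \eqref{pinch}, each of the two ratios
\begin{equation}\label{ratios}
\frac{2\theta}{a(1-v)^2w},\qquad\frac{2q}{av(4-v^3)}
\end{equation}
lies in $[0.99,1.007]$, since $\theta=a\int_1^sN't^{-2}dt$ and $q=a\int_s^\infty N't^{-2}dt$.

(i) We have $\theta\le0.68\cdot2(1-v^3)(1-v)\le N'(1-av)=\sigma N'/s$.

(ii) We use $r\ge0.98v^2$ and $q\sigma\ge0.66(2-v^3/2)(1-0.668v)$. First,
\[
\tfrac56q\sigma-(a-r)\ge0.15-0.56v+0.98v^2>0.
\]
The second inequality is equivalent to $s+6r+\frac53q\sigma\ge7a$. Since $s\ge4-4v$, the left-hand side is at least $6.2-5.47v+5.33v^2\ge4.79>7a$.

(iii) We have $N-3\le2s+v^2-3=(1-v)^2(2+v)/v$. By \eqref{ratios}, the right-hand side of (iii), multiplied by $v/(1-v)^2$, is at least
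\begin{align*}
w\Big(\frac{1.635}{4-v^3}+0.275(1-0.668v)\Big)&\ge w\,(0.683-0.184v+0.1v^3)\\
&\ge2.049+0.814v+0.315v^2.
\end{align*}
This exceeds $2+v$, because $0.186^2<4\cdot0.049\cdot0.315$.
\end{proof}

\begin{lem}\label{algebra}
Let $0<q<1$, $\theta=1-q$ and $2-n\le\min\{\frac56q,\frac16+\frac5{18}q\}$. If $\tau(B)=1$, then
\[
\tfrac12(\Tr B-n)^2+\tfrac14|B-B^T|^2+\theta\det(B-I)\ge\theta\big(n-1+\tfrac56q\big)(\nu(B)-\Tr B).
\]
\end{lem}

\begin{proof}
Write $B=R_1\diag(b_1,b_2,b_3)R_2$ and $R=R_2R_1$. For fixed $b_i$, both sides are affine functions of $\Tr B=\sum R_{ii}b_i$ and $e_2(B)=\sum R_{ii}b_jb_k$. The diagonal of a rotation is a convex combination of the diagonals of the four diagonal rotations, see \cite{Ho}. So we may assume that $B$ is diagonal, with entries $b_i$ up to two changes of sign.

Let $x=\Tr B$ and $\nu=\nu(B)$. The condition $\tau(B)=1$ gives $\det B=\nu-2$, and $2e_2(B)=x^2-|B|^2$. The claim therefore becomes
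\begin{equation}\label{diag}
q(x-n)^2+\theta(\nu-n)^2+\theta\Delta\ge\tfrac53q\theta(\nu-x),\qquad\Delta:=|B|^2-2-(\nu-2)^2.
\end{equation}

\emph{Matrices of the first kind.} Here $\Delta=2(b_1-1)(1-b_2)(1-b_3)$, which is nonnegative by \eqref{between}. Moreover, $\nu-x=2y$, where $y=0$ or $y=b_j+b_k\ge0$. The first two terms in \eqref{diag} add up to at least $4q\theta y^2$, so \eqref{diag} holds if $y=0$ or $y\ge5/6$.

Let $0<y<5/6$. Since $b_1+b_2\ge1$, there are two possibilities. If $y=b_1+b_3$, then $x=b_2-y\le1-y$, and we set $z=0$. If $y=b_2+b_3$, then $x=b_1-y$, and we set $z=b_1-1$. In the latter case $b_2b_3\le1/4$, and $\det B=\nu-2$ gives $(1-b_2)(1-b_3)=z(1-b_2b_3)$. Thus, in both cases,
\[
\Delta\ge\tfrac32z^2,\qquad n-1+y\le|x-n|+z.
\]
By assumption, $n-1\ge\frac56(1-\frac q3)$. The Cauchy--Schwarz inequality yields
\[
q(x-n)^2+\tfrac32\theta z^2\ge\frac{q\theta\,(n-1+y)^2}{1-q/3}\ge\frac{4q\theta\,(n-1)y}{1-q/3}\ge\tfrac{10}3q\theta y,
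\]
and \eqref{diag} follows.

\emph{Matrices of the second kind.} Let $d=-\det B=2-\nu>0$ and $\rho=\frac56q+n-2$. By assumption,
\begin{equation}\label{rho}
\rho\ge0,\qquad\tfrac{25}{36}q\le\tfrac54\rho+\tfrac5{24}.
\end{equation}
Minimising the difference of the two sides of \eqref{diag} over all $x\in\R$, we see that it suffices to prove
\begin{equation}\label{second}
|B|^2-2+2d\rho+\rho^2\ge\tfrac{25}{36}q.
\end{equation}
We first show that
\begin{equation}\label{last}
|B|^2-2+2d\rho\ge0.23+\min\{\rho,3/2\}.
\end{equation}
If $d\le1/2$, this follows from Lemma \ref{nu}(ii), which gives $|B|^2\ge(2-d)^2\ge\frac94+\frac32(1-2d)$.

If $d\ge1/2$, it is enough to show that $|B|^2>2.23$. Assume the contrary. Then $27d^2\le|B|^6$ gives $d\le0.65$. Schur's inequality for $b_1^2,b_2^2,b_3^2$, together with Lemma \ref{nu}(ii), reads
\[
|B|^4+9d^2|B|^{-2}\ge4|\cof B|^2=8d(2-d).
\]
The function $t\mapsto t^2+9d^2/t$ is increasing for $t\ge|B|^2$, so we may replace $|B|^2$ by $2.23$. We get $12.04d^2-16d+4.98\ge0$. But this convex function of $d$ is negative at both $0.5$ and $0.65$, a contradiction. This proves \eqref{last}.

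If $\rho>3/2$, then \eqref{second} follows at once from \eqref{last}. If $\rho\le3/2$, then \eqref{rho} and \eqref{last} show that the difference of the two sides of \eqref{second} is at least $0.23-\frac5{24}-\frac14\rho+\rho^2\ge0.23-\frac5{24}-\frac1{64}>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAB} A. Agazzi, K. Astala, R. Ba\~nuelos et al., \emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.

\bibitem{ALP} L. Angiuli, L. Lorenzi, D. Pallara, \emph{$L^p$-estimates for parabolic systems with unbounded coefficients coupled at zero and first order}, arXiv preprint (2015).

\bibitem{Ba82} J.M. Ball, \emph{Discontinuous equilibrium solutions and cavitation in nonlinear elasticity}, Philos. Trans. Roy. Soc. London Ser. A \textbf{306} (1982), 557--611.

\bibitem{Ba02} J.M. Ball, \emph{Some open problems in elasticity}, in: Geometry, Mechanics, and Dynamics, Springer, New York, 2002, 3--59.

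\bibitem{BM} J.M. Ball, F. Murat, \emph{$W^{1,p}$-quasiconvexity and variational problems for multiple integrals}, J. Funct. Anal. \textbf{58} (1984), 225--253.

\bibitem{BZ} J.J. Bevan, C.I. Zeppieri, \emph{A simple sufficient condition for the quasiconvexity of elastic stored-energy functions in spaces which allow for cavitation}, Calc. Var. Partial Differential Equations \textbf{55} (2016).

\bibitem{BS} H. Brezis, G. Stampacchia, \emph{Sur la r\'egularit\'e de la solution d'in\'equations elliptiques}, Bull. Soc. Math. France \textbf{96} (1968), 153--180.

\bibitem{BSD} \emph{The Br\'ezis--Strauss decomposition and its applications}, arXiv:2612.06870.

\bibitem{DM} B. Dacorogna, P. Mar\'echal, \emph{Convex $SO(N)\times SO(n)$-invariant functions and refinements of von Neumann's inequality}, Ann. Fac. Sci. Toulouse Math. \textbf{16} (2007), 71--89.

\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

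\bibitem{GL} A.N. Gent, P.B. Lindley, \emph{Internal rupture of bonded rubber cylinders in tension}, Proc. Roy. Soc. London Ser. A \textbf{249} (1959), 195--205.

\bibitem{HS} D. Henao, S. Serfaty, \emph{Energy estimates and cavity interaction for a critical-exponent cavitation model}, Comm. Pure Appl. Math. \textbf{66} (2013), 1028--1101.

\bibitem{Ho} A. Horn, \emph{Doubly stochastic matrices and the diagonal of a rotation matrix}, Amer. J. Math. \textbf{76} (1954), 620--630.

\bibitem{JS} R.D. James, S.J. Spector, \emph{The formation of filamentary voids in solids}, J. Mech. Phys. Solids \textbf{39} (1991), 783--813.

\bibitem{MSS} S. M\"uller, J. Sivaloganathan, S.J. Spector, \emph{An isoperimetric estimate and $W^{1,p}$-quasiconvexity in nonlinear elasticity}, Calc. Var. Partial Differential Equations \textbf{8} (1999), 159--176.

\bibitem{MS} S. M\"uller, S.J. Spector, \emph{An existence theory for nonlinear elasticity that allows for cavitation}, Arch. Rational Mech. Anal. \textbf{131} (1995), 1--66.

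\bibitem{OSS} Y. Ouyang, D. Spector, C.B. Stockdale, \emph{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Si} J. Sivaloganathan, \emph{A field theory approach to stability of radial equilibria in nonlinear elasticity}, Math. Proc. Cambridge Philos. Soc. \textbf{99} (1986), 589--604.

\bibitem{SS} J. Sivaloganathan, S.J. Spector, \emph{On the symmetry of energy-minimising deformations in nonlinear elasticity. I: Incompressible materials; II: Compressible materials}, Arch. Ration. Mech. Anal. \textbf{196} (2010), 363--394 and 395--431.

\end{thebibliography}

\end{document}
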